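\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathrsfs}

\begin{document}

\newtheorem{thm}{Theorem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\qed}{\hfill \mbox{\rule{.1in}{.1in}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{A finitely presented group with a small action on a real tree and no small splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer Shalen's question on small actions on $\R$-trees negatively for finitely presented groups. The same construction gives a finitely presented group with no finite hierarchy over small subgroups.
\end{abstract}

Call a group {\it small} if it has no non-abelian free subgroup. Degenerations of hyperbolic structures produce actions on $\R$-trees with small arc stabilizers, and Shalen \cite{Sh} asked whether a finitely generated group with such an action has a simplicial one. We are concerned with the following case.
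\\

\noindent {\bf Shalen's Question for finitely presented groups} {\it
Suppose that a finitely presented group $G$ acts on an $\R$-tree with small arc stabilizers and without a global fixed point. Must $G$ split over a small subgroup?
}\\

The answer is yes for stable actions, by work of Rips and of Bestvina and Feighn \cite{BF2}. Later structure theorems, such as those of Guirardel \cite{Gu} and Fioravanti \cite{Fi}, also place finiteness hypotheses on the arc stabilizers. For finitely generated groups, Dunwoody \cite{Du} showed that the answer is no, and Minasyan \cite{Mi} found a group that acts non-trivially on an $\R$-tree with finite arc stabilizers and does not split at all. Both groups are direct limits, given by infinite presentations. To our knowledge, the finitely presented case has remained open. We show that stability cannot be dropped.
\\

\noindent {\bf Theorem \ref{mainA}} {\it
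There is a torsion-free finitely presented group that acts on an $\R$-tree without a global fixed point, with arc stabilizers solvable of derived length at most $3$, and that does not split over any small subgroup.
}\\

Our construction comes from the study of hierarchies. Finitely presented groups are accessible over small subgroups \cite{BF1}, and one may ask whether they are also strongly accessible over them. Delzant and Potyagailo \cite{DP} considered elementary families, and Vavrichek \cite{Va} applied their work to hyperbolic groups without 2-torsion. Louder and Touikan \cite{LT} (see also \cite{Hi}) found a gap in \cite{DP}. They proved that slender JSJ hierarchies are finite, given a chain condition and the absence of dihedral actions, and noted that their method does not reach beyond slender groups and elementary families. For small subgroups in general, strong accessibility turns out to be false.
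\\

\noindent {\bf Theorem \ref{mainB}} {\it
There is a torsion-free finitely presented group $G$ with the following property. If $\mathscr{C}$ is any family of small subgroups of $G$ that contains all solvable subgroups of derived length at most $3$, then $G$ has no finite hierarchy over $\mathscr{C}$.
}\\

Our argument has a parallel in \cite{Va}. There, an arbitrary maximal splitting is controlled by a model tree that maps onto it equivariantly. The large vertex groups of the two trees agree, so every hierarchy inherits the descent of the model. By contrast, we build a group whose model trees map to all of its small splittings but never stop descending. The fold analysis in \cite{Va} requires edge groups to grow by finite index, which rules out that two of them generate a hyperbolic element. This fails in our construction, which uses two chains of abelian groups that grow in opposite directions along a line and generate free groups where they overlap. The line is modelled on an ordered abelian group $\Omega$. When $\Omega$ has an infinite descending chain of convex subgroups we obtain Theorem \ref{mainB}. When $\Omega$ is dense in $\R$ there is no room for even a first splitting, and we obtain Theorem \ref{mainA}. The proofs do not depend on the results of \cite{DP}, \cite{LT} or \cite{Va}.
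\\

We first fix some terminology. A {\it tree} is simplicial unless it is called an $\R$-tree, and actions on trees are without inversions. An element or subgroup is {\it elliptic} if it fixes a vertex. The stabilizer of an arc means its pointwise stabilizer. A group {\it splits} over a subgroup if that subgroup is an edge stabilizer for an action on a tree with one orbit of edges and no fixed vertex.

A {\it hierarchy} for $G$ over a family $\mathscr{C}$ is a rooted tree of subgroups, with $G$ at the root, in which the children of a group are the vertex groups of a non-trivial graph of groups decomposition of it over $\mathscr{C}$. The hierarchy is {\it finite} if it has finitely many levels and each group without children either is small or does not split over a member of $\mathscr{C}$. Allowing small terminal groups only strengthens Theorem \ref{mainB}.

We will use the following standard facts about actions on trees \cite{Se, PV}.
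\begin{enumerate}
\item[(T1)] Three subtrees that meet pairwise have a common vertex.
\item[(T2)] A finitely generated group whose elements are all elliptic is elliptic.
\item[(T3)] A small group fixes a vertex, or fixes an end, or preserves a line on which it acts as an infinite dihedral group. In the first two cases it has a homomorphism to $\Z$ whose absolute value is the translation length.
\item[(T4)] If edge stabilizers are small, then an elliptic subgroup that is not small fixes exactly one vertex and no end.
\end{enumerate}

We will also need Higman's embedding theorem \cite{Hig}, in the torsion-free form recorded in \cite{Ch}.

\begin{thm}\label{higman}
Every finitely generated, recursively presented, torsion-free group embeds in a finitely presented torsion-free group.
\end{thm}

The input to the construction is a totally ordered abelian group $\Omega$ with an order-preserving automorphism $x$. Throughout, $(\Omega,x)$ is one of the following.
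\begin{itemize}
\item The {\it real case}: $\Omega=\Z+\Z\sqrt2\subset\R$, and $x$ is the identity.
\item The {\it polynomial case}: $\Omega=\Z[x,x^{-1}]$, and $x$ acts by multiplication. A non-zero element is uniquely of the form $(x-1)^ng$ with $n\ge0$ and $g(1)\neq0$, and we call it positive if $g(1)>0$.
\end{itemize}

Let $Q=\Z\wr\Z^2$, where $d$ generates the group $\Z$ and $\sigma,x$ are a basis of $\Z^2$. Let $Q$ act on $\Omega$ with $d$ and $\sigma$ acting trivially, and put $\Gamma=\Omega\rtimes Q$. This group is finitely generated, torsion-free and metabelian. We write $t_\omega$ for the element of $\Gamma$ corresponding to $\omega\in\Omega$. Letting $t_\omega$ act as translation by $\omega$, we get an order-preserving action $(\gamma,\omega)\mapsto\gamma\cdot\omega$ of $\Gamma$ on the set $\Omega$.

The next lemma provides a densely ordered chain of subgroups, with the member at $0$ finitely generated over $Q$. The device of a shift and a diagonal matrix is due to P.~Hall \cite{Ha}.

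\begin{lem}\label{module}
There is a $\Gamma$-module $M$, torsion-free as an abelian group, with subgroups $M_\omega$ for $\omega\in\Omega$ and an element $e\in M_0$, such that:
\begin{enumerate}
\item $M=\bigcup_\omega M_\omega$, and $M_\omega\subset M_c$ whenever $\omega<c$;
\item $\gamma M_\omega=M_{\gamma\cdot\omega}$ for all $\gamma\in\Gamma$;
\item $M_0$ is generated by $e$ as a $\Z Q$-module;
\item $e$ has infinite order modulo $M_{<0}=\bigcup_{\omega<0}M_\omega$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof} Let $k$ be the fraction field of the group ring $\mathbb{Q}[\Omega]$, whose basis we write as $\{y^\omega\}$. Taking the largest exponent defines a degree homomorphism $k^\times\to\Omega$, and $x$ acts on $k$ by $y^\omega\mapsto y^{x\omega}$. List the negative elements of $\Omega$ computably as $(\omega_j)_{j\in\Z}$. Put $u_j=1+y^{\omega_j}$, and let $R\subset k$ be the subring generated by all $u_j^{\pm1}$. Then $R$ is $x$-invariant and contains $y^\omega$ for every $\omega\le0$. Each $u_j$ has degree $0$, so the non-zero elements of $R$ have degree at most $0$.

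On $\bigoplus_{j\in\Z}ke_j$ define
$$\sigma(\lambda e_j)=\lambda e_{j+1},\quad x(\lambda e_j)=(x\lambda)e_j,\quad d(\lambda e_j)=u_j\lambda e_j,\quad t_\omega(\lambda e_j)=y^\omega\lambda e_j .$$
The maps $\sigma$ and $x$ commute, and the conjugates of $d$ under $\langle\sigma,x\rangle$ are diagonal and $k$-linear. Also $t_\omega$ commutes with $\sigma$, and $xt_\omega x^{-1}=t_{x\omega}$. So these formulas define an action of $\Gamma$.

Set $M_0=\bigoplus_jRe_j$, $M_\omega=y^\omega M_0$, $M=\bigcup_\omega M_\omega$ and $e=e_0$. If $\omega<c$ then $y^{\omega-c}\in R$, which gives 1. Since $M_0$ is $Q$-invariant, we have 2. The element $\sigma^{-j}d\sigma^j$ acts on $ke_0$ as multiplication by $u_j$. Hence the $\Z Q$-module generated by $e$ contains $Re_0$, and 3 follows. Finally, the non-zero coordinates of an element of $M_{<0}$ have negative degree, which gives 4. \qed\\

Let $M'$ be a second copy of $M$, with the same action of $Q$, but with $t_\omega$ acting as multiplication by $y^{-\omega}$. Let $M'_0$ and $e'$ be the copies of $M_0$ and $e$, and put $M'_c=t_cM'_0$. Again $\gamma M'_c=M'_{\gamma\cdot c}$, but now $M'_c$ decreases as $c$ increases.

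\begin{definition}
For a non-empty convex subset $I\subset\Omega$, put $M_I=\bigcup_{\omega\in I}M_\omega$ and $M'_I=\bigcup_{c\in I}M'_c$. Let $W_I$ be the quotient of $M_I*M'_I$ by the relations
$$[M_\omega,M'_c]=1\qquad\mbox{for all }\omega,c\in I\mbox{ with }\omega<c .$$
Write $W=W_\Omega$ and $H=W\rtimes\Gamma$.
\end{definition}

The group $\Gamma$ permutes the relations of $W$, so $H$ is well defined. The natural map $W_I\to M\times M'$ shows that $M_I$ and $M'_I$ embed in $W_I$. We single out the following subgroups of $H$:
$$L=M\rtimes\Gamma,\quad L'=M'\rtimes\Gamma,\quad A=M_0\rtimes Q,\quad A'=M'_0\rtimes Q,\quad P=\langle A,A'\rangle .$$
By Lemma \ref{module}, these groups and $H$ are finitely generated. The first four are solvable of derived length at most $3$.

Every cut in $\Omega$ splits $W$ over an abelian group, as we now show.

\begin{lem}\label{line}
Let a convex set $I\subset\Omega$ be partitioned into non-empty convex sets $\cdots<I_j<I_{j+1}<\cdots$, where $j$ ranges over an interval of $\Z$, and suppose that no $I_j$ has a least or a greatest element. Then $W_I$ is the fundamental group of the line of groups with vertex groups $W_{I_j}$ and edge groups $M_{I_j}\times M'_{I_{j+1}}$. In particular, each $W_{I_j}$ embeds in $W_I$.
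\end{lem}

\noindent{\bf Proof} We have $M_{I_j}\subset M_\omega$ for every $\omega\in I_{j+1}$, and $M'_{I_{j+1}}\subset M'_c$ for every $c\in I_j$. Since $I_j$ has no greatest element, $M_{I_j}$ and $M'_{I_{j+1}}$ therefore commute in $W_{I_j}$. Since $I_{j+1}$ has no least element, they commute in $W_{I_{j+1}}$. Mapping to $M\times M'$ shows that their direct product embeds in both groups.

The fundamental group of this line of groups is the quotient of $M_I*M'_I$ by those relations $[M_\omega,M'_c]=1$ in which $\omega<c$ lie in a common $I_j$. If instead $\omega\in I_j$ and $c$ lies in a later set, then $M'_c\subset M'_{I_{j+1}}$, so the relation holds already. Thus the fundamental group is $W_I$. \qed

\begin{lem}\label{basic}
The elements $e$ and $e'$ generate a free subgroup of rank two in $P$. The group $H$ is torsion-free and recursively presented.
\end{lem}

\noindent{\bf Proof} Put $M'_{>0}=\bigcup_{c>0}M'_c$. If $\omega<c$, then $\omega<0$ or $c>0$. So there is a homomorphism
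$$W\to (M/M_{<0})*(M'/M'_{>0}).$$
By Lemma \ref{module}, $e$ and $e'$ map to elements of infinite order in the two factors. This proves the first statement.

For a finite chain $c_1<\cdots<c_n$ in $\Omega$, consider the quotient of $M_{c_n}*M'_{c_1}$ by the relations $[M_{c_i},M'_{c_j}]=1$ for $i<j$. It is the fundamental group of a line of groups with vertex groups $M_{c_i}\times M'_{c_{i+1}}$, for $0\le i\le n$, and edge groups $M_{c_i}\times M'_{c_{i+2}}$. Here $M_{c_0}$ and $M'_{c_{n+1}}$ are read as trivial. So this quotient is torsion-free. Since $W$ is the direct limit of these quotients, $W$ and $H$ are torsion-free.

The order on $\Omega$, the arithmetic of $k$ and $\Gamma$, and the action in Lemma \ref{module} are computable. The sets $M_\omega$ and $M'_c$ are recursively enumerable, uniformly in $\omega$ and $c$. So $H$ has a recursively enumerable presentation on the generating set $M\cup M'\cup\Gamma$. Being finitely generated, it is recursively presented. \qed\\

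A finitely generated subgroup of $H$ is again recursively presented. By Theorem \ref{higman}, we may embed $P$ in a finitely presented torsion-free group $K_0$. Let $F_2$ be free of rank two, and set
$$K=K_0\times F_2,\qquad G_\Omega=H*_PK .$$
The group $G_\Omega$ is torsion-free. The purpose of $K$ is to absorb the infinitely many relations of $W$, in the following sense.

\begin{lem}\label{extend}
Suppose that we are given homomorphisms from $L$, $L'$ and $K$ to a group $\widetilde G$. Suppose that the first two agree on $\Gamma$, the first and third agree on $A$, and the second and third agree on $A'$. Then they extend to a homomorphism $G_\Omega\to\widetilde G$.
\end{lem}

\noindent{\bf Proof} The first two maps define a homomorphism on $L*_\Gamma L'=(M*M')\rtimes\Gamma$. For $\omega<0$, the groups $M_\omega\subset A$ and $M'_0\subset A'$ commute in $K$, so their images commute. Every defining relation of $W$ is a $\Gamma$-conjugate of one of these. We therefore get a homomorphism $H\to\widetilde G$. It agrees with the map from $K$ on $A$ and $A'$, and hence on $P$. \qed\\

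For an $x$-invariant subgroup $\Lambda\subset\Omega$, let $G_\Lambda$ be the subgroup of $G_\Omega$ generated by $K$ and the $t_\omega$ with $\omega\in\Lambda$. The next proposition controls all the small splittings of these groups, and plays the part of the comparison of trees in \cite{Va}.

\begin{prop}\label{compare}
Let $G_\Lambda$ act on a tree $\tau$ with small edge stabilizers. Then $K$ fixes a vertex $v$, which is the only vertex fixed by $P$. Moreover, there is an $x$-invariant homomorphism $\chi:\Lambda\to\Z$ such that $t_\omega$ fixes $v$ for every $\omega\in\ker\chi$.
\end{prop}

\noindent{\bf Proof} Neither factor of $K=K_0\times F_2$ is small. Suppose that an element of one factor is hyperbolic. The other factor then preserves its axis, and so is an extension of a small group by a virtually cyclic group. Such an extension is small, which is a contradiction. By (T2) and (T4), each factor therefore fixes exactly one vertex. As the factors commute, it is the same vertex $v$. By Lemma \ref{basic} and (T4), $P$ fixes no other vertex.

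Let $\Gamma_\Lambda=\Lambda\rtimes Q$. Let $N\subset M$ and $N'\subset M'$ be the unions of the $M_\omega$ and of the $M'_\omega$ over $\omega\in\Lambda$, and consider the solvable subgroups
$$L_\Lambda=N\rtimes\Gamma_\Lambda,\qquad L'_\Lambda=N'\rtimes\Gamma_\Lambda$$
of $G_\Lambda$. Every element of $N$ or $N'$ is conjugate in $G_\Lambda$ into $K$, and so is elliptic.

We claim that each of $L_\Lambda$ and $L'_\Lambda$ fixes a vertex or an end. Suppose that $L_\Lambda$ does not, the other case being symmetric. By (T3), it acts on a line $\ell$ as an infinite dihedral group. The image of $N$ in this group is a normal subgroup without non-trivial translations, so $N$ fixes $\ell$ pointwise. Thus $\Gamma_\Lambda$ acts on $\ell$ as an infinite dihedral group, and fixes no vertex or end of $\tau$. It follows from (T3) that $L'_\Lambda$ also acts dihedrally on a line. That line is $\ell$, because it is the axis of a hyperbolic element of $\Gamma_\Lambda$. As before, $N'$ fixes $\ell$ pointwise. Now the free group $\langle e,e'\rangle$ fixes an edge, which is impossible. This proves the claim.

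By (T3), there are homomorphisms $\chi:L_\Lambda\to\Z$ and $\chi':L'_\Lambda\to\Z$ whose absolute values are the translation length. Their restrictions to $\Lambda$ are invariant under conjugation by $x$ and have the same kernel. Let $\omega$ lie in this kernel. The group $\langle A,t_\omega\rangle$ is finitely generated and lies in $\ker\chi$, so it is elliptic by (T2). Likewise $\langle A',t_\omega\rangle$ is elliptic. Hence the fixed subtrees of $A$, $A'$ and $t_\omega$ meet pairwise, and by (T1) they have a common vertex. This vertex is fixed by $P$, so it is $v$. \qed\\

We turn to the real case, in which $\Gamma=\Omega\times Q$. We obtain an $\R$-tree by integrating the splittings of Lemma \ref{line}.

\begin{lem}\label{rtree}
In the real case, $H$ acts on an $\R$-tree $T$ so that $P$ fixes a point, $t_\omega$ fixes no point for $\omega\ne0$, and the stabilizer of each non-degenerate arc is solvable of derived length at most $3$.
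\end{lem}

\noindent{\bf Proof} Let $D=\R-\Omega$. For $r\in D$, put $I_r^-=\Omega\cap(-\infty,r)$ and $I_r^+=\Omega\cap(r,\infty)$. Lemma \ref{line} gives
$$W=W_{I_r^-}*_{E_r}W_{I_r^+},\qquad E_r=M_{I_r^-}\times M'_{I_r^+}.$$
Let $\tau_r$ be the Bass--Serre tree, with base edge $\varepsilon_r$ joining the vertices $v_r^-$ and $v_r^+$.

For a fixed $w\in W$, the set $\{r\in D:w\in E_r\}$ is convex in $D$. Indeed, let $(m,m')$ be the image of $w$ in $M\times M'$. Then $w\in E_r$ exactly when $w=mm'$, $m\in M_{I_r^-}$ and $m'\in M'_{I_r^+}$. The first condition does not involve $r$, the second persists as $r$ increases, and the third persists as $r$ decreases.

For $p=(w,s)\in W\times\R$ and $r\in D-\{s\}$, let $p_r$ be the vertex $wv_r^-$ if $s<r$, and $wv_r^+$ if $s>r$. Write $\rho_r(p,p')$ for the distance from $p_r$ to $p'_r$ in $\tau_r$. If $\omega\in\Omega$ and $m\in M_\omega\cup M'_\omega$, then
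\begin{equation}\label{glue}
(wm,\omega)_r=(w,\omega)_r\qquad\mbox{for all }r\in D.
\end{equation}
Such elements $m$ generate $W$. So any two points $p,p'$ are joined by a finite chain of bounded segments $\{w_i\}\times J_i$, in which consecutive endpoints are related as in (\ref{glue}).

For $r$ different from the endpoints of the $J_i$, this chain gives an edge path from $p_r$ to $p'_r$. The path crosses $w_i\varepsilon_r$ once for each $i$ with $r\in J_i$, and $\rho_r(p,p')$ is the number of edges that it crosses an odd number of times. This number depends only on which $J_i$ contain $r$ and on which $w_i^{-1}w_j$ lie in $E_r$. Hence $r\mapsto\rho_r(p,p')$ is a step function with bounded support, and
$$\rho(p,p')=\int_D\rho_r(p,p')\,dr$$
is a pseudo-metric on $W\times\R$. Let $T$ be the associated metric space.

Given four points of $W\times\R$, we can choose $r_1<\cdots<r_n$ in $D$ and weights $\lambda_i>0$ such that $\rho=\sum\lambda_i\rho_{r_i}$ on these points. Apply Lemma \ref{line} to the partition of $\Omega$ by the $r_i$. The resulting Bass--Serre tree collapses onto each $\tau_{r_i}$. If its edges over $r_i$ are given length $\lambda_i$, then it contains four vertices whose distances are given by $\sum\lambda_i\rho_{r_i}$. So $T$ satisfies the four-point condition. Each line $\{w\}\times\R$ embeds isometrically in $T$, and the chains above show that $T$ is path connected. Therefore $T$ is an $\R$-tree.

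Let $W$ act on the first coordinate by left multiplication, and let $\gamma=t_\omega q\in\Gamma$, with $q\in Q$, act by
$$\gamma(w,s)=(\gamma w\gamma^{-1},s+\omega).$$
Conjugation by $\gamma$ carries the splitting at $r$ to the splitting at $r+\omega$, so this is an isometric action of $H$. By (\ref{glue}), $P$ fixes $(1,0)$.

If $r$ lies between $s$ and $s'$, then $(w,s)_r\ne(w',s')_r$. It follows that $\rho((w,s),(w',s'))\ge|s-s'|$, so the coordinate $s$ is well defined on $T$. An element of $H$ changes $s$ by its image under $H\to\Omega$. Hence every element with a fixed point lies in $W\rtimes Q$, and in particular $t_\omega$ has no fixed point for $\omega\neq0$.

An arc of $T$ is covered by finitely many of the lines $\{w\}\times\R$. So, if it is non-degenerate, it contains a translate of a segment $\{1\}\times[s,s']$ with $s<s'$. The group $Q$ fixes this segment. If $w\in W$ fixes it, then $w$ fixes both ends of $\varepsilon_r$ for almost every $r\in(s,s')$. By convexity, $w\in E_r$ for every $r\in D\cap(s,s')$. So the stabilizer of the segment lies in $E_r\rtimes Q$ for any such $r$, and this group has derived length at most $3$. \qed

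\begin{lem}\label{fp}
In the real case, $G_\Omega$ is finitely presented.
\end{lem}

\noindent{\bf Proof} Let $\alpha=-1$ and $\beta=-\sqrt2$. These form a basis of $\Omega$, and $y^\alpha,y^\beta\in R$. Let $\widetilde G$ be obtained from a finite presentation of $K$ by adding generators $t_\alpha,t_\beta$, the relation $[t_\alpha,t_\beta]=1$, and, for $\omega\in\{\alpha,\beta\}$, the relations
$$[t_\omega,d]=[t_\omega,\sigma]=[t_\omega,x]=1,\qquad t_\omega e\,t_\omega^{-1}=y^\omega e,\qquad t_\omega^{-1}e'\,t_\omega=y^\omega e' .$$
Here $y^\omega e\in M_0$ and $y^\omega e'\in M'_0$ are regarded as elements of $K$. All these relations hold in $G_\Omega$, so there is a surjection $\widetilde G\to G_\Omega$. We construct its inverse.

The commutation relations give a homomorphism $\Gamma\to\widetilde G$. Let $\Sigma$ be the monoid generated by $\alpha$ and $\beta$. The group $M_0$ is generated by the $Q$-conjugates of $e$, and $Q$ commutes with $t_\omega$ and with multiplication by $y^\omega$. Hence, in $\widetilde G$,
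$$t_\omega m\,t_\omega^{-1}=y^\omega m\qquad\mbox{for all }m\in M_0\mbox{ and }\omega\in\Sigma .$$
For $m\in M$, choose $\omega\in\Sigma$ with $y^\omega m\in M_0$, and put $\phi(m)=t_\omega^{-1}(y^\omega m)t_\omega$. Comparing two choices $\omega,\omega'$ with $\omega+\omega'$ shows that $\phi$ is a well-defined homomorphism. It extends the given map on $M_0$. It is equivariant for $Q$ and for $\Sigma$, and hence for $\Gamma$. We thus get a homomorphism $L\to\widetilde G$, and in the same way a homomorphism $L'\to\widetilde G$. Lemma \ref{extend} now gives a homomorphism $G_\Omega\to\widetilde G$, and the composite $\widetilde G\to G_\Omega\to\widetilde G$ fixes each generator. \qed\\

We are ready to answer Shalen's question.

\begin{thm}\label{mainA}
There is a torsion-free finitely presented group that acts on an $\R$-tree without a global fixed point, with arc stabilizers solvable of derived length at most $3$, and that does not split over any small subgroup.
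\end{thm}

\noindent{\bf Proof} Take $G=G_\Omega=H*_PK$ in the real case. It is torsion-free, and it is finitely presented by Lemma \ref{fp}.

In the Bass--Serre tree of $H*_PK$, replace each vertex in the orbit of the vertex of $H$ by a copy of the $\R$-tree $T$ of Lemma \ref{rtree}. Attach the incident edges equivariantly, at the translates of a point fixed by $P$, and then shrink these edges to points. The result is an $\R$-tree on which $G$ acts, and on which $t_\omega$ has no fixed point for $\omega\neq0$. Two different copies of $T$ share at most one point, and every non-degenerate arc has a non-degenerate subarc in some copy. The stabilizer of the arc preserves that copy, and so is conjugate into an arc stabilizer for the action of $H$ on $T$. Hence it is solvable of derived length at most $3$.

Now let $G$ act on a tree with small edge stabilizers, and let $v$ and $\chi$ be given by Proposition \ref{compare} with $\Lambda=\Omega$. Since $\Omega\cong\Z^2$, there is some $\omega>0$ in $\ker\chi$, and $t_\omega$ fixes $v$. The order on $\Omega$ is archimedean, so
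$$M=\bigcup_{n\ge0}t_\omega^{n}M_0t_\omega^{-n},\qquad M'=\bigcup_{n\ge0}t_\omega^{-n}M'_0t_\omega^{n}.$$
Thus $M$ and $M'$ fix $v$. For every $c\in\Omega$, the group $t_cPt_c^{-1}=\langle M_c,M'_c,Q\rangle$ therefore fixes $v$. But its only fixed vertex is $t_cv$. So every $t_c$ fixes $v$, and hence $G$ fixes $v$. This shows that $G$ does not split over a small subgroup. \qed\\

For the rest of the paper we are in the polynomial case. Put $\Omega_n=(x-1)^n\Omega$. These are $x$-invariant convex subgroups, and $\Omega_n/\Omega_{n+1}$ is infinite cyclic, with $x$ acting trivially on it. Write $G_n=G_{\Omega_n}$. The next lemma supplies our model trees.

\begin{lem}\label{hnn}
For each $n\ge0$, the group $G_n$ is an HNN extension of $G_{n+1}$ over a solvable subgroup of derived length at most $3$. Moreover, $G_{n+1}$ is elliptic in every action of $G_n$ on a tree with small edge stabilizers.
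\end{lem}

\noindent{\bf Proof} Let $\Gamma_n=\Omega_n\rtimes Q$ and $H_n=W_{\Omega_n}\rtimes\Gamma_n$. Apply Lemma \ref{line} to the partition of $\Omega_n$ into the cosets $I_j=j(x-1)^n+\Omega_{n+1}$, for $j\in\Z$. The group $\Gamma_n$ acts on the resulting line of groups. Its subgroup $\Gamma_{n+1}$ preserves each $I_j$, and $t_{(x-1)^n}$ carries $I_j$ to $I_{j+1}$.

So $H_n$ acts on the Bass--Serre tree of this line of groups, with one orbit of vertices and one orbit of edges. The vertex group is $H_{n+1}$, and the edge group is
$$S_n=(M_{I_0}\times M'_{I_1})\rtimes\Gamma_{n+1},$$
which has derived length at most $3$. Thus $H_n$ is an HNN extension of $H_{n+1}$ over $S_n$.

In particular, each $H_n$ embeds in $H$, as the subgroup generated by $P$ and the $t_\omega$ with $\omega\in\Omega_n$. It follows that $G_n=H_n*_PK$. Since $P\subset H_{n+1}$, the group $G_n$ is an HNN extension of $H_{n+1}*_PK=G_{n+1}$ over $S_n$.

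An $x$-invariant homomorphism $\Omega_n\to\Z$ vanishes on $(x-1)\Omega_n=\Omega_{n+1}$. So the last statement follows from Proposition \ref{compare}. \qed\\

Equivalently, the Bass--Serre tree of this HNN extension maps equivariantly to every $G_n$-tree with small edge stabilizers. This forces every hierarchy to follow the groups $G_n$.

\begin{thm}\label{mainB}
There is a torsion-free finitely presented group $G$ with the following property. If $\mathscr{C}$ is any family of small subgroups of $G$ that contains all solvable subgroups of derived length at most $3$, then $G$ has no finite hierarchy over $\mathscr{C}$.
\end{thm}

\noindent{\bf Proof} Use Theorem \ref{higman} to embed $L$ and $L'$ in finitely presented torsion-free groups $K_1$ and $K_2$, and set
$$G=K_1*_LG_0*_{L'}K_2 .$$
This group is torsion-free. By Lemma \ref{extend}, it is the quotient of $K*K_1*K_2$ obtained by identifying the two copies of $A$, the two copies of $A'$ and the two copies of $\Gamma$. These three groups are finitely generated, so $G$ is finitely presented.

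Write $G_{-1}=G$. Let $\tau_{-1}$ be the Bass--Serre tree of the displayed decomposition, and for $m\geq0$ let $\tau_m$ be the $G_m$-tree of Lemma \ref{hnn}. For every $m\ge-1$, the edge stabilizers of $\tau_m$ are solvable of derived length at most $3$. The group $K$ fixes exactly one vertex of $\tau_m$, and the stabilizer of that vertex is $G_{m+1}$.

We claim that every subgroup $V$ with $G_n\subset V\subset G$, for some $n\geq 0$, splits over a member of $\mathscr{C}$. Since $G_n\not\subset G_{n+1}$, there is a largest $m\geq-1$ with $V\subset G_m$. As $V$ contains $K$ and does not lie in $G_{m+1}$, it fixes no vertex of $\tau_m$. By (T4), it fixes no end either. So $V$ contains a hyperbolic element. Choose an edge on its axis, and collapse all edges outside the $V$-orbit of that edge. This gives a splitting of $V$ over a solvable group of derived length at most $3$, and proves the claim.

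Suppose now that $G$ has a finite hierarchy over $\mathscr{C}$. We show by induction that, for every $n$, some group at level $n$ contains a conjugate of $G_n$. This holds at level $0$. Let $V$ be such a group at level $n$. It is not small, and by the claim it splits over a member of $\mathscr{C}$, so it has children. The conjugate of $G_n$ acts on the Bass--Serre tree of the decomposition of $V$, with small edge stabilizers. By Lemma \ref{hnn}, a conjugate of $G_{n+1}$ lies in one of the children of $V$. The hierarchy therefore has infinitely many levels, a contradiction. \qed\\

The edge groups $S_n$ are not slender, so Theorem \ref{mainB} does not decide whether the slender JSJ hierarchy of every finitely presented group is finite. We also do not know whether the derived length $3$ can be lowered in either theorem.

\end{document}
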